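# The critical modulus of continuity for 1-d convex integration and rigidity for 2×2 conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study continuous weak solutions of strictly hyperbolic, genuinely nonlinear $2\times2$ systems in one space dimension. No entropy or smallness condition is imposed. Chen, Vasseur & Yu showed that such solutions need not be unique. Cheng, Faile & Krupa proved uniqueness for small periodic $C^\alpha$ solutions with $\alpha>1/2$, and asked what happens in between. We find the exact threshold in the scale of moduli
$$\omega_\Lambda(h)=\exp\Big(-\Lambda\sqrt{\log\tfrac1h\,\log\log\tfrac1h}\Big).$$
If $\Lambda\ge1/\sqrt2$, every weak solution with modulus of continuity $O(\omega_\Lambda)$ is locally Lipschitz, and such solutions are determined by their initial data. This covers $C^\alpha$ for every $\alpha>0$. If $\Lambda<1/\sqrt2$, uniqueness fails for isentropic gas dynamics, for all smooth periodic data away from vacuum.

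## 1. Introduction

We are concerned with the Cauchy problem
$$u_t+f(u)_x=0,\qquad u(0,\cdot)=u^0,\tag{1.1}$$
where $u$ takes values in an open set $\mathcal G\subset\mathbb R^2$. Our only hypothesis on the flux is the following.

> **(GN)** $f\in C^4(\mathcal G)$, the matrix $f'$ has real eigenvalues $\lambda_1<\lambda_2$, and both characteristic fields are genuinely nonlinear on $\mathcal G$.

A pair $(\eta,q)$ with $\nabla q=\nabla\eta\,f'$ is an entropy pair. By a *weak solution* we mean a distributional solution. It is not required to satisfy any entropy inequality.

### 1.1. Continuous weak solutions

Entropy conditions are designed to select shocks, so one may expect them to be unnecessary for continuous solutions. For scalar laws this was confirmed by Dafermos [7]. For systems it is false: Chen, Vasseur & Yu [2] constructed non-unique continuous periodic solutions for $2\times2$ systems satisfying a structural "twisted" condition.

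In the other direction, $C^\alpha$ solutions with $\alpha>1/3$ conserve entropy [5, 9]. Cheng, Faile & Krupa [3, Theorem 1.2] proved that small periodic $C^\alpha$ solutions with $\alpha>1/2$ are unique. They obtained a similar result in $W^{s,p}$ for certain $s>1/2$ [3, Theorem 1.3]. The intermediate range is the subject of their Open Problem #2.

**Question 1.** How much continuity forces a weak solution of (1.1) to be unique?

The incompressible Euler equations [11] suggest a positive critical Hölder exponent. We show that there is none.

### 1.2. Main results

Define $\omega_\Lambda(h)$ as in the abstract for $0<h\le e^{-e}$, and extend it by a constant for larger $h$. Set $\omega_*=\omega_{1/\sqrt2}$. Note that $h^\alpha=o(\omega_*(h))$ as $h\to0$ for every $\alpha>0$.

**Theorem 1.1.** *Assume **(GN)**. Let $\Omega\subset\mathbb R^2$ be open and let $u:\Omega\to\mathcal G$ be a continuous weak solution. Suppose that near each point of $\Omega$ there is a constant $A$ such that*
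$$|u(t,x)-u(t,y)|\le A\,\omega_*(|x-y|).\tag{1.2}$$
*Then $u$ is locally Lipschitz in $\Omega$. In particular, it conserves every entropy.*

**Corollary 1.1.** *Assume **(GN)**. For any $u^0$ there is at most one continuous weak solution of (1.1) on $[0,T]\times\mathbb R$ which takes values in a compact subset of $\mathcal G$ and satisfies (1.2) with a uniform constant. If there is one, then $u^0\in BV_{\rm loc}$.*

We record three consequences.

- Both results apply to weak solutions in $L^\infty_tC^\alpha_x$ for any $\alpha>0$, since the equation provides a continuous representative. Hence they apply in $L^\infty_tW^{s,p}_x$ whenever $sp>1$. For $sp<1$ these spaces allow non-entropic shocks.
- A classical solution cannot be continued past a gradient blow-up as a Hölder continuous weak solution.
- A solution as in Corollary 1.1 which is close to a constant state is the Glimm–Lax solution. Indeed, it is continuous, conserves entropy and has $BV_{\rm loc}$ data, so [3, Corollary 3.1] applies.

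### 1.3. On non-uniqueness in gas dynamics

The constant $1/\sqrt2$ cannot be lowered. Consider the $p$-system
$$v_t-u_x=0,\qquad u_t+p(v)_x=0,\tag{1.3}$$
where $p$ is smooth and $p'<0<p''$ on an open interval. Whenever we discuss (1.3), $u$ denotes the scalar velocity. Let $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem 1.2.** *Let $(v_\circ,u_\circ)$ be a smooth solution of (1.3) on $[0,T]\times\mathbb T$. Fix $0<\Lambda<1/\sqrt2$, $0<t_1<t_2<T$ and $\epsilon>0$. Then there are infinitely many weak solutions of (1.3) on $[0,T]\times\mathbb T$ which*

1. *have modulus of continuity $O(\omega_\Lambda)$ in $(t,x)$,*
2. *differ from $(v_\circ,u_\circ)$ by at most $\epsilon$, and*
3. *equal $(v_\circ,u_\circ)$ for $t\notin(t_1,t_2)$.*

The solution $(v_\circ,u_\circ)$ may be constant. The Lagrangian change of variables [16] is bi-Lipschitz here, so non-uniqueness with the same modulus holds for the isentropic Euler equations with pressure $\rho^\gamma$, $\gamma\ge1$.

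To our knowledge, non-uniqueness of continuous solutions of (1.3) was not known with any modulus. Krupa [12] recently constructed non-unique entropy solutions of a $p$-system. Those solutions are merely bounded, and the pressure law is not genuinely nonlinear.

### 1.4. The origin of the threshold

The following heuristic guides both proofs. A wave of amplitude $b$ and wavelength $h$ breaks in time $h/b$. To keep it continuous, the other family must supply a stress of size $b^2$ which varies on the scale $h$. Only oscillations of wavelength at most $bh$ can be created and destroyed that quickly.

If these oscillations are spread over $M$ scales, each needs amplitude only $b/\sqrt M$. One generation therefore increases $\log(1/b)$ by $\frac12\log M$, and increases $\log(1/h)$ by about $\log(1/b)+M$. The best choice of $M$ is slightly below $\log(1/b)$, and this leads to $\omega_*$.

Several tools come from earlier work.

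- For Theorem 1.1 we use Dafermos' balance on a strip bounded by a characteristic [7], the semiconcavity argument of Hamilton–Jacobi theory, and the commutator of Constantin, E & Titi [5]. The entropies solve Goursat problems, as in [14, 15]. The last step is an integral form of Lax's breakdown argument [13]. A related Liouville theorem for solutions already known to conserve all entropies is due to Ancona, Marconi & Talamini [1].
- For Theorem 1.2 we use convex integration along characteristics, as in [2], together with weakly nonlinear geometric optics [10]. The mollification step follows [6], and the temporal corrector is of the kind used in [4, 8].

The new ingredients are the inequality between the scales $h$ and $bh$ (Proposition 2.1) and the nested profile which nearly saturates it (Lemma 5.1).

### 1.5. Open problems

**Open Problem #1.** The solutions of Theorem 1.2 other than $(v_\circ,u_\circ)$ violate the energy inequality, by weak–strong uniqueness. Must a continuous solution satisfying one strictly convex entropy inequality be locally Lipschitz?

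**Open Problem #2.** For which other systems satisfying **(GN)** is the constant $1/\sqrt2$ sharp?

### 1.6. Outline of the paper

Section 2 states three propositions and derives the main results from them. Sections 3 and 4 prove the two propositions behind rigidity. Sections 5 and 6 prove the one behind non-uniqueness. Appendix A contains the calculus facts about $\omega_*$.

### 1.7. Notation

The letter $K$ and the symbol $O(\cdot)$ denote constants which may change between lines. They never depend on the parameters $h,b,\delta,a,N$ introduced below. An *$i$-characteristic* of a continuous function $u$ is any $C^1$ solution of $\dot\gamma=\lambda_i(u(t,\gamma))$. By Peano's theorem, at least one passes through each point.

## 2. The main ideas and proofs of Theorem 1.1, Corollary 1.1 and Theorem 1.2

### 2.1. An inequality between scales

For $P=(t,x)$ and $h>0$, define
$$D(P,h)=\frac1h\Big|\int_x^{x+h}u(t,y)\,dy-\int_{x-h}^xu(t,y)\,dy\Big|.$$
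Let $V(P,h)$ be the variance of $u(t,\cdot)$ on $(x-h,x+h)$ with respect to normalized Lebesgue measure.

Divide this segment into $2^k$ equal parts, and let $D_k$ be the maximum of $D(P',2^{-k}h)$ over their midpoints $P'$. For continuous $u$, the Haar expansion gives
$$V(P,h)\le\frac14\sum_{k\ge0}D_k^2,\qquad \operatorname*{osc}_{(x-h,x+h)}u(t,\cdot)\le\sum_{k\ge0}D_k.\tag{2.1}$$

For a weak solution, the time derivative of a horizontal average is a difference quotient of $f(u)$. Hence, on a rectangle $\mathcal Q$ with comparable sides,
$$\operatorname*{osc}_{\mathcal Q}u\le K\sup_t\ \operatorname*{osc}_{\{x:(t,x)\in\mathcal Q\}}u(t,\cdot).\tag{2.2}$$

**Proposition 2.1.** *Every state in $\mathcal G$ is the center of a ball $\mathcal W$ for which the following holds, with constants $K_0\ge1$ and $c\ge3$. Let $h>0$, $0<b\le1$ and $P_0=(t_0,x_0)$. Let $u$ be a continuous weak solution with values in $\mathcal W$ on a neighborhood of*
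$$\mathcal Q=\{|t-t_0|\le h/b,\ |x-x_0|\le ch/b\}.$$
*Let $o_0$ be the oscillation of $u$ on $\mathcal Q$, and let $o_1$ be its largest oscillation on a horizontal segment of length $6h$ in $\mathcal Q$. Suppose that*

1. *$V(P,bh)\le b^2$ whenever the corresponding segment lies in $\mathcal Q$;*
2. *$o_0^2\,o_1\le b^2$.*

*Then $D(P_0,h)\le K_0b$.*

Once the Hölder exponent exceeds $1/3$, we can work with exact characteristics.

**Proposition 2.2.** *(i) A weak solution which is locally $C^{2/5}$ is locally Lipschitz and conserves every entropy.*

*(ii) Let $u,\tilde u$ be uniformly continuous weak solutions on $[0,T]\times\mathbb R$, with values in a compact subset of $\mathcal G$, which are locally $C^{2/5}$ for $0<t<T$. If they have the same data $u^0$, then $u=\tilde u$ and $u^0\in BV_{\rm loc}$.*

The value $1/\sqrt2$ enters through the first estimate of the next lemma.

**Lemma 2.1.** *Let $\omega=A\omega_*$ with $A>0$. As $h\to0$,*
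$$\sum_{k\ge0}\omega\big(2^{-k}h\,\omega(h)\big)^2=o\big(\omega(h)^2\big),\qquad \sum_{k\ge0}\omega(2^{-k}h)\le K\omega(h)\log\frac1h.\tag{2.3}$$
*Moreover, $\omega(h)\log^m(1/h)\to0$ for every $m$. For small $h$, $\omega$ is increasing and $h^{-2/5}\omega(h)$ is decreasing.*

### 2.2. Proof of Theorem 1.1 and Corollary 1.1

Let $\alpha=2/5$ and $\omega=A\omega_*$. Around a given point of $\Omega$, choose a disc $\Omega_0$ of small radius $h_0$ on which (1.2) holds and $u$ takes values in a ball $\mathcal W$ from Proposition 2.1. Let $\varrho(P)=\operatorname{dist}(P,\partial\Omega_0)$. For $\delta\in\{1,\frac12,\frac14,\dots\}$ set
$$b_\delta(P,h)=\min\Big\{\omega(h),\ \max\big\{(h/\varrho(P))^\alpha,\ \delta\,\omega(h)\big\}\Big\}.$$
We claim that if $h_0$ is small enough, independently of $\delta$, then
$$D(P,h)\le K_0\,b_\delta(P,h)\qquad\text{for all }P\in\Omega_0,\ h<\varrho(P).\tag{2.4}$$

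For $\delta=1$ this follows from (1.2). Assume it holds for $2\delta$. Fix $(P,h)$ and write $b=b_\delta(P,h)$, $\varrho=\varrho(P)$. If $b=\omega(h)$ there is nothing to prove. Otherwise
$$b=\max\{(h/\varrho)^\alpha,\ \delta\omega(h)\}<\omega(h),$$
so $h/b\le\varrho\,b^{3/2}$. The rectangle $\mathcal Q$ centered at $P$ therefore lies within distance $\varrho/4$ of $P$.

Consider a horizontal segment in $\mathcal Q$ with midpoint $P'$ and half-length $h'$. The inductive hypothesis and the monotonicity in Lemma 2.1 give
$$D(P',h')\le K_0\max\{(2h'/\varrho)^\alpha,\,2\delta\omega(h')\}\le2K_0b\cdot\begin{cases}\omega(h')/\omega(h),&h'\le h,\\ (h'/h)^\alpha,&h'\ge h.\end{cases}\tag{2.5}$$
Since $bh\le h\omega(h)$, (2.1) and (2.3) yield
$$V(P',bh)\le K_0^2b^2\,\omega(h)^{-2}\sum_{k\ge0}\omega\big(2^{-k}h\omega(h)\big)^2\le b^2.$$
Similarly, (2.1)–(2.3) and (2.5) give
$$o_1\le Kb\log\frac1h,\qquad o_0\le Kb^{1-\alpha}\log\frac1h.$$
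Hence
$$o_0^2o_1\le Kb^2\,\omega(h)^{1/5}\log^3\frac1h\le b^2.$$
Proposition 2.1 now gives $D(P,h)\le K_0b$, which proves (2.4).

Letting $\delta\to0$ gives $D(P,h)\le K_0(h/\varrho(P))^\alpha$. By (2.1) and (2.2), $u$ is locally $C^{2/5}$. Theorem 1.1 follows from Proposition 2.2(i).

A solution as in Corollary 1.1 is uniformly continuous by (2.2). The corollary thus follows from Theorem 1.1 and Proposition 2.2(ii). ∎

### 2.3. The iteration for the $p$-system

Fix $\vartheta\in(0,1)$ with $\Lambda^2<\vartheta/2$. Fix $r_0>0$ such that $p'<0<p''$ on the closed $2r_0$-neighborhood of the range of $v_\circ$. On that set the sound speed $\sqrt{-p'}$ lies in some interval $[c_0,c_1]$ with $c_0>0$.

To a small amplitude $a>0$ we associate
$$M=\big\lceil(\log\tfrac1a)^\vartheta\big\rceil,\qquad n=M^{10},\qquad B=\exp(M\log^2M).$$
For each fixed $m$ and all small $a$,
$$n^{mM}\le B,\qquad B^m\le1/a.\tag{2.6}$$

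We consider smooth $(v,u)$ and continuous $R$ on $[0,T]\times\mathbb T$ which satisfy
$$v_t-u_x=0,\qquad u_t+\big(p(v)+R\big)_x=0.\tag{2.7}$$

**Definition 2.1.** Let $N\ge a^{-3}$, $\sigma\in\{\pm1\}$, and let $I$ be a closed time interval. A solution of (2.7) has *type $(a,N,\sigma)$ on $I$* if
$$R=E+\sum_{j=0}^M\alpha_j^2,$$
where $v-v_\circ$, $u-u_\circ$, $E$ and the Lipschitz functions $\alpha_j$ vanish for $t\notin I$, and the following hold.

**(a)** $|\nabla v|+|\nabla u|\le aBN$ and $|E|\le a^2/M^2$.

**(b)** $|\alpha_j|\le a$ and $|\nabla\alpha_j|\le aNn^{4j-1}$. With $\tau=B^2/N$, each $\alpha_j$ vanishes unless $t/\tau\in\mathbb Z+[\frac14,\frac34]$.

**(c)** For $j\ge1$, every $C^1$ curve with $c_0\le\sigma\dot x\le c_1$, and every time interval $J$ of length $n^{3-4j}/N$,
$$\int_J\alpha_j^2(t,x(t))\,dt\le a^2|J|/n.$$

Condition (c) says that a wave travelling in the direction $\sigma$ sees $\alpha_j$ as a sequence of short pulses.

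**Proposition 2.3.** *Let $a$ be sufficiently small. Suppose $(v,u,R)$ has type $(a,N,\sigma)$ on $I\subset[t_1,t_2]$, and $|v-v_\circ|\le r_0$. Put*
$$\lambda=2\Big\lceil\frac N{2a}\Big\rceil,\qquad a'=\frac{3a}{\sqrt M},\qquad N'=B\lambda.$$
*Then there is $(v',u',R')$ of type $(a',N',-\sigma)$ on $I+[-3/N,3/N]$ such that*
$$|v'-v|+|u'-u|\le KMa,\qquad\Big|\iint(v'-v)\psi\Big|\le\frac KN\|\psi\|_{C^2}\quad\text{for all smooth }\psi.\tag{2.8}$$

### 2.4. Proof of Theorem 1.2

Choose a closed interval $I_0\subset(t_1,t_2)$ and a smooth $\psi$ supported in $I_0\times\mathbb T$ with $\psi_{xx}\not\equiv0$. For small $a_0$ set
$$v_0=v_\circ+a_0^3\psi_{xx},\qquad u_0=u_\circ+a_0^3\psi_{xt},\qquad R_0=-a_0^3\psi_{tt}-p(v_0)+p(v_\circ).$$
With $E=R_0$ and all $\alpha_j=0$, this triple has type $(a_0,N_0,1)$ on $I_0$ for every $N_0\ge a_0^{-3}$.

Apply Proposition 2.3 repeatedly to obtain $(v_m,u_m,R_m)$. The sums $\sum M_ma_m$ and $\sum1/N_m$ are at most twice their first terms. For small $a_0$, the intervals therefore stay inside $(t_1,t_2)$, and the total change of $(v,u)$ stays below $\min(r_0,\epsilon)$. Since $|R_m|\le(M_m+2)a_m^2\to0$, the sequence converges uniformly to a weak solution $(v,u)$ of (1.3) with properties 2 and 3.

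To find its modulus, let $\beta_m=\log(1/a_m)$ and $L_m=\log N_m$. Then
$$\beta_{m+1}-\beta_m=\Big(\frac\vartheta2+o(1)\Big)\log\beta_m,\qquad L_{m+1}-L_m=(1+o(1))\beta_m.$$
The increments of $\beta_m^2/\log\beta_m$ are thus $(\vartheta+o(1))\beta_m$. It follows that $L_m\sim\beta_m^2/(\vartheta\log\beta_m)$, that is,
$$\beta_m\sim\sqrt{\tfrac\vartheta2L_m\log L_m}.$$

Let $1/N_{m+1}\le h<1/N_m$. The pair $(v_{m-1},u_{m-1})$ is within $KM_{m-1}a_{m-1}$ of $(v,u)$. Its Lipschitz constant is at most $N_{m-1}\le a_{m-1}N_m$. Over distances at most $h$, the limit therefore varies by at most
$$KM_{m-1}a_{m-1}=e^{-(1+o(1))\beta_{m+1}}\le\omega_\Lambda(1/N_{m+1})\le\omega_\Lambda(h)$$
for large $m$. This is property 1.

Finally, (2.8) gives
$$\iint(v-v_\circ)\psi_{xx}=a_0^3\iint\psi_{xx}^2+O(1/N_0),$$
which is nonzero when $N_0$ is large. So there are solutions different from $(v_\circ,u_\circ)$ and arbitrarily close to it. In particular there are infinitely many. ∎

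## 3. Structure of the system and the strip inequality

Near a given state, choose $C^3$ Riemann coordinates $(w,z)$, so that $\nabla w$ and $\nabla z$ are left eigenvectors for $\lambda_1$ and $\lambda_2$. By **(GN)** we may arrange $\partial_w\lambda_1>0$ and $\partial_z\lambda_2>0$. Entropy pairs are the solutions of $q_w=\lambda_1\eta_w$, $q_z=\lambda_2\eta_z$. The compatibility condition is
$$(\lambda_2-\lambda_1)\eta_{wz}=(\partial_z\lambda_1)\eta_w-(\partial_w\lambda_2)\eta_z.\tag{3.1}$$

We use the classical solvability of the Goursat problem [15, Section 9.3]. Compatible $C^3$ data on two crossing coordinate lines determine a $C^3$ solution of (3.1) on a coordinate rectangle, with norm controlled by the data. Indeed, $(\eta_w,\eta_z)$ solves a linear Volterra system with $C^2$ coefficients.

We treat the first family. The second is handled by exchanging $(w,\lambda_1)$ and $(z,\lambda_2)$.

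### 3.1. Two entropy pairs

Fix a state $d$ with coordinates $(w_d,z_d)$. Let $(\Theta,\Xi)$ be the entropy pair with $\Theta(d)=1$ and
$$\lambda_1\Theta-\Xi=0\ \text{ on }\{w=w_d\},\qquad\lambda_2\Theta-\Xi=\lambda_2(d)-\lambda_1(d)\ \text{ on }\{z=z_d\}.\tag{3.2}$$
To construct it, solve $(\lambda_2-\lambda_1)\Theta_z=(\partial_z\lambda_1)\Theta$ on the first line and $(\lambda_1-\lambda_2)\Theta_w=(\partial_w\lambda_2)\Theta$ on the second. Use the results as Goursat data, and normalize $\Xi(d)=\lambda_1(d)$.

Let $(\Pi,\Sigma)$ be the entropy pair with $\Pi=\Sigma=0$ on $\{w=w_d\}$ and $\Pi=w-w_d$ on $\{z=z_d\}$. Put
$$k=\Pi/\Theta,\qquad H=\Sigma-k\,\Xi.$$

**Lemma 3.1.** *For a sufficiently small ball $\mathcal W$, the following hold uniformly in $d\in\mathcal W$. The functions $(k,z)$ are coordinates on a $(k,z)$-rectangle containing $\mathcal W$. On this rectangle $\frac12\le\Theta\le2$, $k$ is comparable to $w-w_d$, and*
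$$H_k=\lambda_1\Theta-\Xi,\qquad H_{kk}\ge1/K,\qquad|H_z|\le Kk^2.\tag{3.3}$$

*Proof.* The first assertions follow from $\Theta(d)=k_w(d)=1$ and $k=0$ on $\{w=w_d\}$. Differentiating at fixed $z$ gives
$$H_w=k_w(\lambda_1\Theta-\Xi),\qquad(\lambda_1\Theta-\Xi)_w=(\partial_w\lambda_1)\Theta>0.$$
This proves the first two statements in (3.3). By (3.2), $H=H_k=0$ on $\{k=0\}$. Since $H\in C^3$, the third follows. ∎

We also take $\mathcal W$ of diameter at most $1$, with $\sup_{\mathcal W}\lambda_1<\inf_{\mathcal W}\lambda_2$.

### 3.2. The strip inequality

Let $\bar u$ be continuous on a rectangle, with values in $\mathcal W$. Suppose that each of the two pairs above satisfies
$$\eta(\bar u)_t+\big(q(\bar u)+g_\eta\big)_x=e_\eta,\qquad|g_\eta|\le G_0,\quad|e_\eta|\le G_1,\tag{3.4}$$
with $g_\eta$ and $e_\eta$ continuous.

Let $\gamma$ be a 1-characteristic of $\bar u$. Let $\zeta(t)$ be continuous and piecewise $C^1$, of either sign. Define $\gamma_\zeta$ and $\mathcal M_\zeta$ by
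$$\int_{\gamma(t)}^{\gamma_\zeta(t)}\Theta(\bar u)\,dx=\zeta(t),\qquad\mathcal M_\zeta(t)=\int_{\gamma(t)}^{\gamma_\zeta(t)}\Pi(\bar u)\,dx.$$
We assume that the rectangle contains the strip $|x-\gamma(t)|\le2|\zeta(t)|$, in which $\gamma_\zeta$ lies. Write $(k_0,z_0)$ and $(k_1,z_1)$ for the coordinates of $\bar u$ on $\gamma$ and on $\gamma_\zeta$.

**Lemma 3.2.** *We have*
$$\dot{\mathcal M}_\zeta\le k_0\dot\zeta+K\big(\dot\zeta^2+k_1^2|z_1-z_0|+G_0+G_1|\zeta|\big).$$

*Proof.* By (3.4), the function $(t,x)\mapsto\int_{\gamma(t)}^x\eta(\bar u)$ is $C^1$. Hence $\gamma_\zeta$ is piecewise $C^1$.

Set $G=G_0+G_1|\zeta|$. Let $\nu_0$ and $\nu_1$ be the values of $\dot x\,\Theta-\Xi$ along $x=\gamma$ and $x=\gamma_\zeta$. Note that $\dot x\,\Pi-\Sigma=k(\dot x\,\Theta-\Xi)-H$. Integrating (3.4) across the strip gives
$$\dot\zeta=\nu_1-\nu_0+O(G),\qquad\dot{\mathcal M}_\zeta=k_1\nu_1-H(k_1,z_1)-k_0\nu_0+H(k_0,z_0)+O(G).$$
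Since $\gamma$ is a characteristic, $\nu_0=H_k(k_0,z_0)$. Eliminating $\nu_1$ and using (3.3), we get
$$\begin{aligned}\dot{\mathcal M}_\zeta&=k_1\dot\zeta-\big[H(k_1,z_0)-H(k_0,z_0)-H_k(k_0,z_0)(k_1-k_0)\big]+O\big(k_1^2|z_1-z_0|+G\big)\\&\le k_0\dot\zeta+(k_1-k_0)\dot\zeta-\tfrac1K(k_1-k_0)^2+K\big(k_1^2|z_1-z_0|+G\big).\end{aligned}$$
Young's inequality completes the proof. ∎

## 4. Proofs of Proposition 2.1 and Proposition 2.2

Let $u$ be a continuous weak solution with values in $\mathcal W$. Let $\mu_r$ be a standard mollifier in $x$, supported in $[-r,r]$. Set $\bar u=u*\mu_r$ and $\mathcal R=f(u)*\mu_r-f(\bar u)$. Then $\bar u$ is $C^1$, and every $C^2$ entropy pair satisfies
$$\eta(\bar u)_t+\big(q(\bar u)+\nabla\eta(\bar u)\cdot\mathcal R\big)_x=\nabla^2\eta(\bar u)(\bar u_x,\mathcal R).\tag{4.1}$$
By Taylor's formula and the Cauchy–Schwarz inequality,
$$|\mathcal R(P)|\le KV(P,r),\qquad|\bar u_x(P)|\le\frac Kr\,V(P,r)^{1/2}.\tag{4.2}$$

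### 4.1. Proof of Proposition 2.1

Take $c=3+\max_i\sup_{\mathcal W}|\lambda_i|$, $d=u(P_0)$ and $r=bh$. By (4.1), (4.2) and the first hypothesis, (3.4) holds with $G_0=Kb^2$ and $G_1=Kb^2/h$.

Let $\gamma$ be the 1-characteristic of $\bar u$ through $P_0$. Set
$$\zeta(t)=h-b|t-t_0|,\qquad|t-t_0|\le h/b.$$
Apply Lemma 3.2 to $\zeta$ and to $-\zeta$, and add the results. The terms $\pm k_0\dot\zeta$ cancel. In both cases $k_1^2|z_1-z_0|\le Ko_0^2o_1\le Kb^2$. Hence
$$\frac d{dt}\big(\mathcal M_\zeta+\mathcal M_{-\zeta}\big)\le Kb^2.$$
The sum vanishes at $t=t_0\pm h/b$. Integration over the left half of the interval bounds its value at $t_0$ from above, and integration over the right half bounds it from below. Thus
$$|\mathcal M_\zeta(t_0)+\mathcal M_{-\zeta}(t_0)|\le Kbh.\tag{4.3}$$

At time $t_0$ and for $|x-x_0|\le2h$, we have
$$\Theta(\bar u)=1+O(o_1),\qquad\Pi(\bar u)=\nabla w(d)\cdot(\bar u-d)+O(o_1^2).$$
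In particular, $\gamma_{\pm\zeta}(t_0)=x_0\pm h+O(ho_1)$. Replacing $\bar u$ by $u$ changes the integrals over $(x_0,x_0\pm h)$ by $O(ro_1)$. Therefore
$$\mathcal M_\zeta(t_0)+\mathcal M_{-\zeta}(t_0)=\nabla w(d)\cdot\Big(\int_{x_0}^{x_0+h}u\,dx-\int_{x_0-h}^{x_0}u\,dx\Big)+O(ho_1^2+bh).$$
Moreover, $o_1^2\le(o_0^2o_1)^{1/2}\le b$. By (4.3), the $\nabla w(d)$-component of the difference of integrals is $O(bh)$. The second family gives the same bound for its $\nabla z(d)$-component. Hence $D(P_0,h)\le K_0b$. ∎

### 4.2. Proof of Proposition 2.2

We work locally, with values in a ball $\mathcal W$, and write $\alpha=2/5$.

**Step 1: conservation of entropy.** We have $V(P,r)\le Kr^{2\alpha}$. The two error terms in (4.1) are therefore $O(r^{4/5})$ and $O(r^{1/5})$. Letting $r\to0$ shows that $u$ conserves every $C^2$ entropy. Thus Lemma 3.2 applies to $u$ itself, with $G_0=G_1=0$.

**Step 2: $w$ is constant along every 1-characteristic $\gamma$.** Fix $t_0$ and take $d=u(t_0,\gamma(t_0))$, so that $k_0(t_0)=0$. Use the constant functions $\zeta=\pm h$. Since $\Pi=k\Theta$,
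$$\mathcal M_{\pm h}=\pm h\big(k_0+O(h^\alpha)\big).$$
Let $Y=|k_0|+h^\alpha$. Lemma 3.2 gives $\dot{\mathcal M}_{\pm h}\le Kh^\alpha Y^2$. Using both signs, we obtain for $t\ge t_0$
$$Y(t)\le K_1h^\alpha+K_1h^{\alpha-1}\int_{t_0}^tY^2.$$
Hence $Y(t)\le2K_1h^\alpha$ as long as $t-t_0\le h^{1-2\alpha}/(4K_1^2)$. Choosing $h$ to give equality yields
$$|k_0(t)|\le K(t-t_0)^{\alpha/(1-2\alpha)}=K(t-t_0)^2.$$
So the continuous function $w(u(t,\gamma(t)))$ has right derivative zero at every $t_0$, and is constant. Likewise, $z$ is constant along 2-characteristics.

**Step 3: the Lipschitz bound.** Let $\gamma_0,\gamma_1$ be 1-characteristics through $(t_0,x_0)$ and $(t_0,x_0+h)$, where $h>0$. Suppose they carry values $w_0\ne w_1$. They are defined for $|t-t_0|\le T_0$, with $T_0$ locally uniform, and by Step 2 they never meet.

Take $d=u(t_0,x_0)$ and let $m(t)=\int_{\gamma_0}^{\gamma_1}\Theta(u)\,dx>0$. By Step 1, (3.2) and (3.3), $\dot m$ equals the value of $H_k$ on $\gamma_1$. This has the sign of $w_1-w_0$, and its absolute value is at least $|w_1-w_0|/K$.

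Since $m(t_0)\le2h$ and $m$ stays positive in both time directions,
$$|w_1-w_0|\le Kh/T_0.$$
The same holds for $z$. Together with the equation, this proves (i).

In the setting of (ii), the forward half of this argument also applies at $t_0=0$. It bounds the difference quotients of $w(u^0)$ and $z(u^0)$ locally from below. Hence $u^0\in BV_{\rm loc}$.

**Step 4: uniqueness.** By compactness and uniform continuity, each point of the initial line has a neighborhood of uniform size on which $u$ and $\tilde u$ take values in a common ball $\mathcal W$.

For nearby points $x_-<x_+$, consider a 2-characteristic from $(0,x_-)$ and a 1-characteristic from $(0,x_+)$. They meet within time $K(x_+-x_-)$. By Step 2, the state $d$ at the meeting point has coordinates $\big(w(u^0(x_+)),z(u^0(x_-))\big)$.

By (3.2), the integral of $\Theta$ between the two curves decreases at the constant rate $\lambda_2(d)-\lambda_1(d)$. The meeting time is therefore
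$$\frac1{\lambda_2(d)-\lambda_1(d)}\int_{x_-}^{x_+}\Theta(u^0)\,dx.$$
Both this time and $d$ depend only on $u^0$ and $x_\pm$.

Now let $\gamma$ and $\tilde\gamma$ be 1-characteristics of $u$ and $\tilde u$ from $(0,x_+)$. For small $t$, follow a 2-characteristic of $u$ backward from $(t,\gamma(t))$ to a point $(0,x_-)$. A 2-characteristic of $\tilde u$ from that point meets $\tilde\gamma$ at the same time $t$ and in the same state. Thus
$$\tilde u(t,\tilde\gamma(t))=u(t,\gamma(t)).$$
The curves $\gamma$ and $\tilde\gamma$ have equal velocities, so they coincide. Every point lies on some such $\gamma$. Hence $u=\tilde u$ on a time interval of uniform length, and iteration proves (ii). ∎

## 5. The wave profile

We return to the notation of Section 2.3. Let $M',n',B'$ be the parameters associated with $a'$. For small $a$ we have $M\le M'\le2M$ and $B\le B'\le B^3$.

We write $\tilde O(X)$ for a quantity bounded by $B^mX$, with $m$ an absolute constant. By (2.6), a term $\tilde O(a)$ is smaller than any fixed power of $1/B$. Set
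$$h_j=n^{-4j}\quad(0\le j\le M),\qquad\ell_i=B^{-1}(n')^{3/2-4i}\quad(1\le i\le M').$$

The next lemma constructs an approximate solution of a Hamilton–Jacobi equation with prescribed energy $\sum\varphi_j^2$. This energy may be of size $M$. The defect is of size at most $1$, and it is again a sum of short pulses.

**Lemma 5.1.** *Let $e=e(y)$ satisfy $1/K\le|e|\le K$ and $|e'|\le1$. Let $\varphi_0,\dots,\varphi_M$ be Lipschitz functions of $(s,y)\in\mathbb R^2$ which vanish unless $B^2/4\le s\le3B^2/4$, and suppose*
$$|\varphi_j|\le1,\qquad|\nabla\varphi_j|\le\frac K{nh_j},\qquad\int_{s-n^3h_j}^s\varphi_j^2(s',y)\,ds'\le n^2h_j\ \ (j\ge1).\tag{5.1}$$
*Then there are a smooth function $W$ and Lipschitz functions $g_1,\dots,g_{M'}$ of $(s,y,\theta)$, all $2$-periodic in $\theta$, with the following properties.*

1. *$\displaystyle eW_{s\theta}+W_{\theta\theta}^2=\sum_j\varphi_j^2-\sum_ig_i^2+O(M^{-7})$.*
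2. *$|W_{\theta\theta}|\le KM$ and $|W_{\theta\theta\theta}|\le KM/\ell_{M'}$. The derivatives of $W$ of order at most $3$, and the first derivatives of the $g_i$, are $\tilde O(1)$.*
3. *$|g_i|\le(M')^{-1/2}$ and $|\partial_\theta g_i|\le K(M')^{-1/2}/\ell_i$. For fixed $(s,y)$, the set $\{g_i\ne0\}$ meets each $\theta$-interval of length $1/B$ in measure at most $2\ell_i$.*

*These functions vanish when $s$ is at distance more than $1$ from the $s$-supports of the $\varphi_j$. They inherit any common period of $e$ and the $\varphi_j$ in $y$.*

*Proof.* We stack $M+1$ square waves. Each lives on the plateaus of the preceding ones and is transported by them.

**Step 1: regularized square waves.** For $d\ge0$, let
$$b_i(d)=\cos\Big(\frac\pi2\min\{1,d/\ell_i\}\Big),\qquad\Upsilon(d)=\frac1{M'}\sum_{i=1}^{M'}b_i(d)^2.$$
The function $\sqrt{1-\Upsilon}$ is $(M')^{-1/2}$ times the Euclidean norm of the corresponding vector of sines. It is therefore $K/\ell_{M'}$-Lipschitz. It vanishes at $0$ and equals $1$ for $d\ge\ell_1$.

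Let $S(\theta)=(-1)^{\lfloor\theta\rfloor}$, and define
$$S_j(\theta)=S(\theta/h_j)\sqrt{1-\Upsilon(\operatorname{dist}(\theta,h_j\mathbb Z))},\qquad Z_j(\theta)=\int_0^\theta S_j.$$
Then $S_j$ is Lipschitz, $Z_j$ is $2h_j$-periodic, and $|Z_j|\le h_j$.

**Step 2: phases and cutoffs.** Define recursively
$$\theta_j=\theta-\frac2e\sum_{i<j}\varepsilon_i\int_0^s\varphi_i(s',y)\,ds',\qquad\varepsilon_j=S(\theta_j/h_j).$$
For $1\le j\le M$, choose a smooth $1$-periodic function $\kappa^{(j)}$ with values in $[0,1]$. We require that it vanish within distance $2j/n$ of $\mathbb Z$ and equal $1$ beyond distance $(2j+1)/n$. We also require its first two derivatives to be $O(n)$ and $O(n^2)$. Put
$$\kappa_0=1,\qquad\kappa_j=\prod_{i<j}\kappa^{(j)}(\theta_i/h_i).$$

By induction over the factors, $\kappa_j$ is continuous, and the signs $\varepsilon_0,\dots,\varepsilon_{j-1}$ are locally constant on $\{\kappa_j>0\}$. On that set, for $i\le j$,
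$$\partial_\theta\theta_i=1,\qquad e\,\partial_s\theta_i=-2\sum_{l<i}\varepsilon_l\varphi_l,\qquad\partial_y\theta_i=\tilde O(1).$$
Hence $\kappa_j$ is Lipschitz. For $j\ge1$, summing a geometric series gives
$$|\partial_\theta\kappa_j|\le\frac{Kn}{h_{j-1}},\qquad|\partial_s\kappa_j|\le\frac{KMn}{h_{j-1}},\qquad|\partial_\theta^2\kappa_j|\le B,\qquad\partial_y\kappa_j=\tilde O(1).\tag{5.2}$$
The cutoffs are nested, and $\ell_1\le1/B\le h_M/n$. Therefore
$$\kappa_i=1\quad\text{and}\quad S_i(\theta_i)=\varepsilon_i\qquad\text{on }\{\kappa_j>0\},\text{ for }i<j.\tag{5.3}$$

Write $\langle\cdot\rangle$ for the mean in $\theta$. We claim that
$$\langle1-\kappa_j^2\rangle\le KM^2/n.\tag{5.4}$$
For fixed $(s,y)$, the map $\theta\mapsto\theta_i$ is a translation on each of $m_i$ subintervals of $[0,2]$, where $m_0=1$ and $m_{i+1}\le2/h_i+2m_i$. Thus $m_i\le1/h_i$. The set where $\theta_i/h_i$ lies within $(2M+1)/n$ of $\mathbb Z$ consequently has measure $O(M/n)$. Summing over $i<j$ gives (5.4).

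**Step 3: the new pulses.** Let $d_j=\operatorname{dist}(\theta_j,h_j\mathbb Z)$, and define
$$g_i=(M')^{-1/2}\sum_{j=0}^M\varphi_j\kappa_j\,b_i(d_j).$$
The $j$-th term vanishes outside the layer $\mathcal L_j=\{\kappa_j>0,\ d_j<\ell_1\}$.

Fix $(s,y)$ and a $\theta$-interval of length $1/B$. Suppose it meets some layer, and let $j$ be the largest index of such a layer. At a point of $\mathcal L_j$ we have $d_l>2h_l/n\ge2/B$ for all $l<j$. By induction on $l$, throughout the interval the signs $\varepsilon_l$ are constant and $d_l>\ell_1$. So the interval meets no other layer, and $\theta_j$ is a single translate of $\theta$ on it.

This proves property 3. It also shows that the layers are disjoint, so
$$\sum_ig_i^2=\sum_j\varphi_j^2\kappa_j^2\big(1-S_j(\theta_j)^2\big).\tag{5.5}$$

**Step 4: the profile.** For $j\ge1$, let
$$F_j(s,y)=\int_0^{n^3h_j}\Big(1-\frac r{n^3h_j}\Big)\varphi_j^2(s-r,y)\,dr.$$
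The last condition in (5.1) gives $0\le F_j\le n^2h_j$ and $\partial_sF_j=\varphi_j^2+O(1/n)$. Define
$$\mathcal A=\sum_{j\ge0}\varphi_j\kappa_jZ_j(\theta_j)+\frac1e\sum_{j\ge1}F_j(1-\kappa_j^2),\qquad\mathcal P=\sum_{j\ge0}\varphi_j\kappa_jS_j(\theta_j).$$
The functions $\mathcal A$, $\mathcal P$ and $g_i$ are Lipschitz with constants $\tilde O(1)$. Moreover, $|\mathcal A_{\theta\theta}|\le KM/\ell_{M'}$.

Using (5.1), (5.2) and $h_j=n^{-4}h_{j-1}$, we find that almost everywhere
$$\mathcal A_\theta=\mathcal P+O(M/n),\tag{5.6}$$
$$e\mathcal A_s=-2\sum_{i<j}\varepsilon_i\varphi_i\varphi_j\kappa_jS_j(\theta_j)+\sum_j\varphi_j^2(1-\kappa_j^2)+O(M^2/n).\tag{5.7}$$
By (5.3), the first sum in (5.7) cancels the cross terms of $\mathcal P^2$. With (5.5), this gives
$$e\mathcal A_s+\mathcal P^2=\sum_j\varphi_j^2-\sum_ig_i^2+O(M^2/n).\tag{5.8}$$

The mean of the first sum in (5.7) is $O(M^2/n^3)$. To see this, integrate by parts in $\theta$, using $|Z_j|\le h_j$ and (5.2). Together with (5.4), this gives $\partial_s\langle\mathcal A\rangle=O(M^3/n)$. So (5.8) holds for $\mathcal A-\langle\mathcal A\rangle$, with error $O(M^3/n)=O(M^{-7})$.

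Finally, mollify $\mathcal A-\langle\mathcal A\rangle$ in all variables at scale $B^{-m}$, with $m$ a large absolute constant. Let $W$ be the primitive in $\theta$ which vanishes at $\theta=0$. It is periodic because the mean has been removed.

The functions $e,\mathcal P,\varphi_j,g_i$ have Lipschitz constants $\tilde O(1)$. Hence (5.6) and (5.8) survive the mollification, with additional errors $O(1/B)$. Since $|\mathcal P|\le M+1$, properties 1 and 2 follow. The claims about supports and periodicity are clear from the formulas. ∎

## 6. Proof of Proposition 2.3

### 6.1. Step 1: mollification

Let $\mu$ be a space-time mollifier at scale $1/(B^3N)$. Put
$$\bar v=v_\circ+(v-v_\circ)*\mu,\qquad\bar u=u_\circ+(u-u_\circ)*\mu,$$
$$\bar R=R*\mu+\big(p(v)-p(v_\circ)\big)*\mu-p(\bar v)+p(v_\circ).$$
This triple solves (2.7). By (a), $|\bar v-v|+|\bar u-u|\le Ka/B^2$, and
$$\nabla^k(\bar v,\bar u)=\tilde O(aN^k),\qquad1\le k\le4.\tag{6.1}$$

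The commutator $p(v)*\mu-p(v*\mu)$ is $O(a^2/B^4)$. Mollification changes $v_\circ$ and $p(v_\circ)$ by $O(1/N)=O(a^3)$. By (b), it changes each $\alpha_j^2$ by $O(a^2/B^2)$. With $\bar E=E*\mu$, we therefore have
$$\bar R=\sum_j\alpha_j^2+\bar E+O(a^2/B),\qquad|\bar E|\le a^2/M^2,\qquad\nabla^k\bar E=\tilde O(a^2N^k)\ \ (k\le3).\tag{6.2}$$

### 6.2. Step 2: the main perturbation

Let $\bar c=\sqrt{-p'(\bar v)}$ and $\Box=\partial_t^2-\bar c^{\,2}\partial_x^2$. On each window $[l\tau,(l+1)\tau]$, $l\in\mathbb Z$, that meets $I$, solve
$$\xi_t+\sigma\bar c\,\xi_x=0,\qquad\xi(l\tau,x)=x.$$
Introduce the variables
$$s=N(t-l\tau)\in[0,B^2],\qquad y=N\xi,\qquad\theta=\lambda\xi.$$
Let $c_*(y)$ and $\kappa_*(y)$ be the values of $\bar c$ and $p''(\bar v)/2$ at $(l\tau,y/N)$.

In the variables $(Nt,Nx)$, the derivatives of $\bar c$ are $\tilde O(a)$ by (6.1), and the window has length $B^2$. Gronwall's inequality gives
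$$\xi_x=1+\tilde O(a),\qquad\xi_t=-\sigma c_*+\tilde O(a),\qquad\nabla^k\xi=\tilde O(aN^{k-1})\quad(k=2,3).\tag{6.3}$$
Also, $p''(\bar v)/2=\kappa_*+\tilde O(a)$, and the first three derivatives of $c_*$ and $\kappa_*$ are $\tilde O(a)$.

Since $\xi_t^2=\bar c^{\,2}\xi_x^2$, every function of the form $F(t,\xi)$ satisfies
$$\Box F=F_{tt}+2\xi_tF_{t\xi}+(\Box\xi)F_\xi.\tag{6.4}$$
On the right, $t$ and $\xi$ are treated as independent variables.

Regard $\varphi_j=\alpha_j/a$ as functions of $(s,y)$, extended by zero outside the window. By (b) and (c) they satisfy (5.1). Apply Lemma 5.1 with $e=-2\sigma c_*\kappa_*^{-1/2}$, and set
$$\Psi_1=\frac a{\lambda^2\sqrt{\kappa_*(y)}}\,W(s,y,\theta).$$
This function vanishes near the ends of each window. It is $1$-periodic in $x$, because $\lambda$ is an even integer.

Since $N/\lambda=a(1+O(a))$, (6.3) and (6.4) give
$$\partial_x^2\Psi_1=a\kappa_*^{-1/2}W_{\theta\theta}+\tilde O(a^2),\qquad\Box\Psi_1=a^2eW_{s\theta}+\tilde O(a^3).$$
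Consequently,
$$\Box\Psi_1+\tfrac12p''(\bar v)(\partial_x^2\Psi_1)^2=\sum_j\alpha_j^2-a^2\sum_ig_i^2+O(a^2M^{-7}).\tag{6.5}$$

### 6.3. Step 3: the temporal correctors

We now create the gaps in time required by (b) at the next stage. Let $\tau'=(B')^2/N'$. Then
$$B\le\lambda\tau'\le B^5,\qquad N\tau'=\tilde O(a).$$
Fix a smooth $1$-periodic function $\chi$, supported in $\mathbb Z+[\frac14,\frac34]$, with $0\le\chi\le2$ and $\int_0^1\chi^2=1$. Let $X$ be a periodic solution of $X''=1-\chi^2$.

Let $\zeta(t)\in[0,1]$ be a smooth cutoff which equals $1$ within distance $2/N$ of $I$ and vanishes beyond distance $3/N$. We take its $k$-th derivative to be $O(N^k)$.

On each window, let $\Gamma(s,y,\theta)$ be a mollification of $\sum g_i^2$ at scale $B^{-m}$, with $m$ a large absolute constant. Then $0\le\Gamma\le1$ and $\Gamma=\sum g_i^2+O(1/B)$. The derivatives of $\Gamma$ up to order $3$ are $\tilde O(1)$. Define
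$$\Gamma_1=\int_0^\theta(\Gamma-\langle\Gamma\rangle),\qquad\Gamma_0=a^2\langle\Gamma\rangle+\bar E+\frac{a^2\zeta^2}M,$$
$$\Psi_2=-\frac{a^2\tau'}{2\sigma c_*\lambda}\,\Gamma_1\,X'(t/\tau'),\qquad\Psi_3=(\tau')^2\,\Gamma_0\,X(t/\tau').$$

Apply (6.4) to $\Psi_2$. The middle term equals $a^2(\Gamma-\langle\Gamma\rangle)X''+\tilde O(a^3)$. The first term is $O(a^2/(\lambda\tau'))+\tilde O(a^3)$, and the last is $\tilde O(a^3)$.

Since $\nabla^k\Gamma_0=\tilde O(a^2N^k)$, we also have $\Box\Psi_3=\Gamma_0X''+\tilde O(a^3)$. Writing $\chi$ for $\chi(t/\tau')$, we obtain
$$\Box(\Psi_2+\Psi_3)=(1-\chi^2)\Big(a^2\sum_ig_i^2+\bar E+\frac{a^2\zeta^2}M\Big)+O(a^2/B).\tag{6.6}$$
Direct differentiation gives
$$\nabla^2(\Psi_2+\Psi_3)=\tilde O(a^2),\qquad\nabla^3(\Psi_2+\Psi_3)=\tilde O(a^2\lambda).\tag{6.7}$$

### 6.4. Step 4: putting the pieces together

Let $\Psi=\Psi_1+\Psi_2+\Psi_3$, and define
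$$v'=\bar v+\Psi_{xx},\qquad u'=\bar u+\Psi_{xt},\qquad R'=\bar R+\frac{a^2\zeta^2}M-\Psi_{tt}-p(v')+p(\bar v).$$
This triple solves (2.7), because $\zeta$ depends only on $t$. It equals $(v_\circ,u_\circ,0)$ outside $I+[-3/N,3/N]$.

We have $|\nabla^2\Psi|\le KMa$ and $|\Psi|\le1/N$. Together with Step 1, these give (2.8). Clearly $N'\ge(a')^{-3}$.

By Taylor's formula and (6.7),
$$\Psi_{tt}+p(v')-p(\bar v)=\Box\Psi+\tfrac12p''(\bar v)(\partial_x^2\Psi_1)^2+\tilde O(a^3).$$
Combining this with (6.2), (6.5) and (6.6), we find
$$R'=E'+\sum_{i=0}^{M'}(\alpha_i')^2,\qquad E'=O(a^2M^{-7}),$$
where
$$\alpha_0'=\chi\zeta\sqrt{a^2/M+\bar E},\qquad\alpha_i'=a\chi g_i\quad(1\le i\le M').$$
Here we used that $\zeta=1$ on the support of $\bar E$. It remains to check the conditions of Definition 2.1.

*Condition (a).* The bound on $E'$ holds because $(a'/M')^2\ge a^2M^{-3}$. By Lemma 5.1, (6.1), (6.3) and (6.7),
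$$|\nabla v'|+|\nabla u'|\le\frac{KMa\lambda}{\ell_{M'}}+\tilde O(a^2\lambda)\le KMaN'(n')^{4M'}\le a'B'N'.$$

*Condition (b).* The support condition holds because of the factor $\chi$. The bound $|\alpha_i'|\le a'$ follows from $\chi\le2$, $|\bar E|\le a^2/M$ and property 3 of Lemma 5.1. Next,
$$|\nabla\alpha_0'|\le Ka'/\tau'+\tilde O(aN)\le a'N'/n'.$$
For $i\ge1$ we have $\lambda/\ell_i=N'(n')^{4i-3/2}$. Hence
$$|\nabla\alpha_i'|\le Ka'\Big(\frac1{\tau'}+\frac\lambda{\ell_i}\Big)+\tilde O(aN)\le a'N'(n')^{4i-1}.$$

*Condition (c).* Consider a curve with $c_0\le-\sigma\dot x\le c_1$. Let $J$ have length $(n')^{3-4i}/N'$, where $i\ge1$. Since $g_i$ vanishes on the first and last quarters of each window, we may assume that $J$ lies in a single window.

Along the curve, $\dot\theta=\lambda\xi_x(\dot x-\sigma\bar c)$ has a fixed sign, and $c_0\lambda\le|\dot\theta|\le3c_1\lambda$. During $J$, the variable $\theta$ therefore sweeps an interval of length at most $1/B$. The variables $(s,y)$ change by $O(a)$, so freezing them changes $g_i$ by only $\tilde O(a)$.

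We now use property 3 of Lemma 5.1 and the identity $\ell_i/\lambda=(n')^{-3/2}|J|$:
$$\int_J(\alpha_i')^2\,dt\le4a^2\Big(\frac{K\ell_i}{M'\lambda}+\tilde O(a)|J|\Big)\le\frac{(a')^2|J|}{n'}.$$
This completes the proof of Proposition 2.3. ∎

## Appendix A. Proof of Lemma 2.1

Let $L=\log(1/h)$ and $\phi(L)=(\frac12L\log L)^{1/2}$, so that $\omega(h)=Ae^{-\phi(L)}$. For large $L$,
$$\phi\phi'=\tfrac14(1+\log L),\qquad\frac1{\phi'}\le K\sqrt{\frac L{\log L}},\qquad|\phi''|\le\frac{K\phi}{L^2}.$$
Moreover, $\phi'\to0$ and $(1/\phi')'\to0$. The last two sentences of the lemma follow at once.

Comparison with an integral and l'Hôpital's rule give, for $m=1,2$,
$$\sum_{k\ge0}e^{-m\phi(L+k\log2)}\le K\frac{e^{-m\phi(L)}}{\phi'(L)}.\tag{A.1}$$
The case $m=1$ gives the second estimate in (2.3).

For the first estimate, let $L_1=\log\frac1{h\omega(h)}=L+\phi(L)-\log A$. By Taylor's formula,
$$\phi(L_1)-\phi(L)=\phi\phi'+O\big(\phi'+\phi^3/L^2\big)=\tfrac14\log L+O(1).$$
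Applying (A.1) with $m=2$ at $L_1$, we conclude that
$$\frac1{\omega(h)^2}\sum_{k\ge0}\omega\big(2^{-k}h\omega(h)\big)^2\le KL^{-1/2}\sqrt{\frac L{\log L}}=\frac K{\sqrt{\log L}}\longrightarrow0.\qquad∎$$
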